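\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cons}[thm]{Consequence}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\EO}{EO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}

\title[Degenerations and the monodromy kernel]{Degenerations and the monodromy kernel of even-dimensional hypersurfaces}
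\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a finite central group, the kernel of the monodromy
representation for smooth hypersurfaces of even positive dimension and degree at
least eleven.  It is generated by one-parameter degenerations with trivial
monodromy, and degenerations to a single singular point of type $E_{14}$ suffice.
It follows that the partial compactifications on which the period map becomes
proper have arithmetic fundamental group, up to a finite kernel, and that their
local systems are virtually tautological.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $U\subset|\mathcal O_{\bP^{n+1}}(d)|$ be the space of smooth hypersurfaces of
dimension $n$ and degree $d$.  Its fundamental group acts on the lattice $H$ of
vanishing cycles of a base hypersurface.  For even $n$, this gives an exact
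sequence
$$
1\longrightarrow K\longrightarrow\pi_1(U)\overset{\rho}{\longrightarrow}\Gamma\longrightarrow1,
\qquad\Gamma\subseteq\Or(H).
$$
Two of the three groups are well understood.  Beauville \cite{Bea}, building on
Ebeling \cite{Ebe84}, identified $\Gamma$ as a subgroup of finite index in
$\Or(H)$, and L\"onne \cite{Lon} found a presentation of $\pi_1(U)$.  The kernel
$K$, which is the analogue of the Torelli group, is harder to describe.  Carlson
and Toledo \cite{CT} proved that it is large: outside a few cases it has a
Zariski-dense representation in a non-compact semisimple group.  To our knowledge,
geometric generators have been available only in low degree, where Torelli
theorems identify the moduli space with an open part of a locally symmetric
variety.

There is one evident source of elements of $K$.

\begin{defn}[Degeneration loops]
  Let $\varphi:\bD\to|\mathcal O_{\bP^{n+1}}(d)|$ be a holomorphic map from a
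  disc, with $\varphi(\bD\setminus\{0\})\subset U$.  The image of a small circle
  around $0$ defines a conjugacy class in $\pi_1(U)$.  We call its elements
  \emph{degeneration loops with central fibre $\varphi(0)$}.
\end{defn}

For example, the square of a meridian of the discriminant is a degeneration loop
that lies in $K$.  In the moduli space of curves of genus at least three, the
degeneration loops with trivial monodromy are products of separating twists, and
by Johnson \cite{Joh} they generate a subgroup of infinite index in the Torelli
group.  We show that even-dimensional hypersurfaces behave differently.

\begin{thm}[Generators for the monodromy kernel]\label{thm:main}
  Let $n\geq2$ be even.  Assume that $d\geq11$ if $n=2$, and that $d\geq8$ if
  $n\geq4$.  Then there is a hypersurface $X_0$ of degree $d$ with exactly one
  singular point, of type
  $$
  E_{14}:\qquad x_1^3+x_2^8+x_3^2+\dots+x_{n+1}^2=0,
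  $$
  with the following property.  If $N\subseteq K$ is generated by those
  degeneration loops with central fibre $X_0$ that have trivial monodromy, then
  $K/N$ is a finite, central subgroup of $\pi_1(U)/N$.
\end{thm}

\begin{rem}
  We do not compute the finite group $K/N$, and we do not expect the bounds on
  $d$ to be optimal.
\end{rem}

\subsection{Application: the completed period map}

Let $\Gamma_0\subseteq\Gamma$ be a neat subgroup of finite index, and let
$U_0\to U$ be the associated \'etale cover.  Choose a smooth compactification of
$U_0$ with simple normal crossing boundary.  Let $Y$ be the complement of those
boundary components around which the monodromy is non-trivial.  Griffiths
\cite{Gri} showed that the period map extends to a proper map on $Y$.  The period
domain is not Hermitian here, and the image of $Y$ has large codimension.
Nevertheless, the period map sees almost all of the fundamental group.

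\begin{thm}[Fundamental group of the completion]\label{thm:completion}
  For $n$ and $d$ as in Theorem~\ref{thm:main}, the monodromy map
  $\pi_1(Y)\to\Gamma_0$ is surjective, with finite, central kernel.
\end{thm}

\subsection{Application: local systems}

Following an idea of Carlson and Toledo that was developed by Simpson \cite{Sim},
Eyssidieux and M\'egy \cite{EM} enlarge $U$ to an orbifold by adding the
hypersurfaces with simple singularities.  For surfaces of degree at least five,
they conjecture that the monodromy representation of this orbifold has infinite
kernel.  They also ask whether its fundamental group has representations other
than those obtained from $\rho$, \cite[Sect.~1.2]{EM}.  We decide neither point for
their orbifold.  We settle both once the singularity $E_{14}$ is admitted as well:
the kernel becomes finite, and the representations are as follows.

\begin{thm}[Local systems are virtually tautological]\label{thm:rigid}
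  In the setting of Theorem~\ref{thm:main}, let $r:\pi_1(U)\to\GL_k(\bC)$ be a
  representation that is trivial on $N$.  Then, on a subgroup of finite index, $r$
  is the composition of a lift of $\rho$ to $\Spin(H_\bC)$ with an algebraic
  representation of $\Spin(H_\bC)$.
\end{thm}

\subsection{Structure of the paper}

Section~\ref{sec:notation} collects what we need about lattices and reflections.

\subsubsection*{Part~\ref*{part:1}}

This part is group-theoretic.  Section~\ref{sec:criterion} gives a criterion for a
group acting on a lattice to act with central kernel.  The idea is to lift an
abelian group of transvections on which the kernel must act trivially.  It is
modelled on the proof that $K_2$ is central in the Steinberg group,
\cite[\S5]{Mil}.  We combine it with the simple connectivity of a complex of
hyperbolic planes, due to Charney \cite{Cha} and to Galatius and Randal-Williams
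\cite{GRW}.  Brendle, Margalit and Putman \cite{BMP} used related complexes to
generate the hyperelliptic Torelli group.  Section~\ref{sec:posets} verifies the
criterion for groups attached to products of chains, adding one generator at a
time.

\subsubsection*{Part~\ref*{part:2}}

Section~\ref{sec:generators} constructs generators of $\pi_1(U)$ indexed by a
product of chains.  Their relations are a variant of those found by L\"onne
\cite{Lon}.  We derive them directly, because we also need to know that fourteen
of the generators come from one singular point.  At that point, the work of
Brieskorn and Looijenga on periods of K3 surfaces describes the local monodromy
kernel.  Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and
Section~\ref{sec:applications} the two applications.

\section{Notation and elementary facts}\label{sec:notation}

\subsection{Global conventions}

We write $[k]=\{1,\dots,k\}$.  An \emph{involution} is a group element $s$ with
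$s^2=1$.  Two elements $s$ and $t$ \emph{braid} if $sts=tst$.

A \emph{lattice} is a finitely generated free abelian group $\Lambda$ with an even
symmetric bilinear form, which may be degenerate.  A \emph{root} is a vector
$\alpha$ with $(\alpha,\alpha)=2$, and $r_\alpha(x)=x-(x,\alpha)\alpha$ is its
reflection.  Two roots are \emph{adjacent} if their product is $\pm1$, and a set of
roots is \emph{connected} if its adjacency graph is.  A \emph{hyperbolic pair} is
a pair $h=(e,f)$ of isotropic vectors with $(e,f)=1$.  It spans a copy of the
hyperbolic plane $\II$, which is an orthogonal direct summand.  A lattice
\emph{has $k$ planes} if it contains $k$ mutually orthogonal hyperbolic pairs.

\subsection{Transvections}

For $e$ isotropic and $\lambda\perp e$, the Eichler transvection is the isometry
$$
E(e,\lambda)(x)=x+(x,e)\lambda-(x,\lambda)e-\tfrac12(\lambda,\lambda)(x,e)e.
$$
It is additive in $\lambda$.  If $g$ is an isometry and $\alpha\perp e$ is a root,
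then
\begin{equation}\label{eq:eichler}
  gE(e,\lambda)g^{-1}=E(ge,g\lambda)\quad\text{and}\quad E(e,\alpha)=r_\alpha r_{\alpha+e}.
\end{equation}
For a sublattice $M\subseteq\Lambda$, let $\EO(M)\subseteq\Or(\Lambda)$ be generated
by all $E(e,\lambda)$, where $h=(e,f)$ is a hyperbolic pair in $M$ and
$\lambda\in M\cap h^\perp$.  The next fact is the elementary divisor theorem for
$2\times2$ matrices.

\begin{fact}[{cf.~\cite[Sect.~3]{GHS}}]\label{fact:SL2}
  Let $h=(e,f)$ and $k$ be orthogonal hyperbolic pairs.  Every vector of $\Lambda$
  can be moved into $h^\perp$ by a product of transvections $E(e,\lambda)$ and
  $E(f,\lambda)$, with $\lambda$ in the span of $k$. \qed
\end{fact}

The following arguments go back to Eichler.  We include them because our lattices
can be degenerate.

\begin{lem}\label{lem:eichler}
  Let $M\subseteq\Lambda$ have two planes, and let $h=(e,f)$ be a hyperbolic pair
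  in $M$.
  \begin{enumerate}
  \item The transvections $E(e,\lambda)$ and $E(f,\lambda)$ with
    $\lambda\in M\cap h^\perp$ generate $\EO(M)$, and this group is transitive on
    the hyperbolic pairs of $M$.  In particular, if $M$ has $k$ planes, then
    $M\cap h^\perp$ has $k-1$ planes.
  \item If $\alpha\in M$ satisfies $(\alpha,M)=\bZ$, then its $\EO(M)$-orbit spans
    $M$.
  \item If $\beta\in\Lambda$ is a root with $(\beta,M)=\bZ$, then $\EO(M)$ and
    $r_\beta$ generate a group that contains $\EO(M+\bZ\beta)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  For (1), assume first that $h$ is orthogonal to another pair in $M$.  Let $(x,y)$
  be any pair in $M$.  By Fact~\ref{fact:SL2}, we may assume that $x\perp h$.  If
  $\lambda$ is the projection of $y$ to $h^\perp$, then $E(f,-x)E(e,-\lambda)$ maps
  $x$ to $e$.  It maps $y$ into $f+\mu+\bZ e$ for some $\mu\perp h$, and
  $E(e,-\mu)$ takes this isotropic vector to $f$.  This proves transitivity.  It
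  follows that the assumption on $h$ always holds, and \eqref{eq:eichler} gives the
  remaining assertion.

  For (2), we may assume that $\alpha\perp h$.  Choose $\mu\in M\cap h^\perp$ with
  $(\mu,\alpha)=1$.  Then $E(e,\mu)\alpha=\alpha-e$, so the span of the orbit
  contains $e$, and likewise $f$.  Since $E(e,\lambda)f\in f+\lambda+\bZ e$, it
  contains $M\cap h^\perp$.

  For (3), move $\beta$ into $h^\perp$ by an element of $\EO(M)$.  This changes
  $\beta$ by a vector of $M$.  Choose $\mu\in M\cap h^\perp$ with $(\mu,\beta)=1$.
  Then $r_\beta E(e,\mu)r_\beta=E(e,\mu-\beta)$.  The group therefore contains
  $E(e,\beta)$, and likewise $E(f,\beta)$.  Now apply (1).
\end{proof}

\subsection{Lattices and groups attached to posets}

Let $P$ be a finite poset with least element $o$.  Let $\Lambda_P$ be the lattice
with basis $P$ in which $(p,p)=2$, and in which distinct elements have product $1$
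if they are comparable and $0$ otherwise.

\begin{defn}[$P$-groups]\label{def:Pgroup}
  A \emph{$P$-group} is a group $W$ acting on $\Lambda_P$, generated by involutions
  $(s_p)_{p\in P}$ that act as the reflections $r_p$ and satisfy the following.
  \begin{enumerate}
  \item[(R1)] If $p$ and $q$ are incomparable, then $s_p$ and $s_q$ commute.
  \item[(R2)] If $p<q$, then $s_p$ and $s_q$ braid.
  \item[(R3)] If $p<q<r$, then $s_r$ commutes with $s_ps_qs_p$.
  \end{enumerate}
\end{defn}

For three involutions that braid pairwise, Relation~(R3) is symmetric in the three,
as one sees by conjugating with one of them.  If $p$ and $q$ are distinct and
comparable, we write $s_{p-q}:=s_ps_qs_p$.  This element acts as $r_{p-q}$.

The poset $[2]\times[\ell]$ is called a \emph{ladder}.  Its elements are
$a_j=(1,j)$ and $b_j=(2,j)$, so that $a_i<b_j$ exactly if $i\leq j$.  The ladder
$Q:=[2]\times[6]$ plays a special role.  Up to the sign of the form, $\Lambda_Q$ is
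the Milnor lattice of $x^3+y^7+z^2$ with a distinguished basis, by Gabrielov's
formula for sums of singularities; see \cite{Ebe19} for a survey.

\begin{fact}[The lattice $\Lambda_Q$, \cite{Ebe84}]\label{fact:Q}
  We have $\Lambda_Q\cong\II\oplus\II\oplus E_8$.  The group generated by the
  twelve reflections $r_q$, $q\in Q$, is transitive on the roots of $\Lambda_Q$.
  \qed
\end{fact}

A \emph{$Q$-system} is a set of twelve roots that has, after suitable changes of
sign, the Gram matrix of $Q$.

\begin{cor}\label{cor:big}
  Let $R$ be a finite, connected set of roots that contains a $Q$-system, and let
  $M$ be its span.  Then the reflections in $R$ generate a group that contains
  $\EO(M)$.
\end{cor}
\begin{proof}
  For a $Q$-system this follows from Fact~\ref{fact:Q} and \eqref{eq:eichler},
  because $\II\oplus E_8$ is spanned by roots.  Add the other roots one at a time,
  using Lemma~\ref{lem:eichler}(3).
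\end{proof}

\begin{rem}[Longer ladders]\label{rem:ladder}
  Consider the following vectors of $\Lambda_Q$:
  \begin{align*}
    u_a&=a_1-a_3-a_4+a_6-b_1-b_2+b_4+b_5,\\
    u_b&=a_1+a_2-a_4-a_5-b_2-b_3+b_5+b_6.
  \end{align*}
  For $i\leq6$ one computes $(u_a,a_i)=(u_b,a_i)=(u_b,b_i)=1$ and $(u_a,b_i)=0$.
  Hence $u_a$ and $u_b$ span an isotropic plane.  In a longer ladder, the vectors
  $a_j-u_a$ and $b_j-u_b$ with $j\geq7$ are therefore orthogonal to $\Lambda_Q$ and
  have the same Gram matrix as the $a_j$ and $b_j$.  It follows that
  $\Lambda_{[2]\times[18]}\cong\Lambda_Q^{\oplus3}$.  This lattice has six planes.
\end{rem}

\part{Groups generated by reflections}\label{part:1}

\section{A criterion for centrality}\label{sec:criterion}

In this section, $W$ is a group that acts by isometries on a lattice $\Lambda$.
Given a sublattice $M$ and a homomorphism $T:M\to W$, we say that $w\in W$
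\emph{respects} $T$ if $wM=M$ and $wT(\mu)w^{-1}=T(w\mu)$ for all $\mu\in M$.

\subsection{Frames}

\begin{defn}[Frame]\label{def:frame}
  Let $h=(e,f)$ be a hyperbolic pair, and set $L:=h^\perp$.  Let $\sigma\in W$ be an
  involution acting as $r_{e+f}$, and let $T:L\to W$ be a homomorphism such that
  $T(\lambda)$ acts as $E(e,\lambda)$.  Write $\Pi\subseteq W$ for the group of
  elements that fix $h$, commute with $\sigma$ and respect $T$.  Let $s\in\Pi$ be an
  involution acting as $r_\alpha$, for a root $\alpha\in L$ with $(\alpha,L)=\bZ$.
  These data form a \emph{frame} if the following hold.
  \begin{enumerate}
  \item[(F1)] The image of $\Pi$ in $\Or(\Lambda)$ contains $\EO(L)$.
  \item[(F2)] The involution $sT(\alpha)$ braids with $\sigma$.
  \item[(F3)] The group $W$ is generated by $\Pi$, $T(L)$ and $\sigma$.
  \end{enumerate}
\end{defn}

We always write $T'(\lambda):=\sigma T(-\lambda)\sigma$.  This element acts as
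$E(f,\lambda)$, and $\Pi$ respects $T'$.

\begin{fact}[{\cite[Thm.~3.2]{GRW}}]\label{fact:GRW}
  Let $\mathcal K(\Lambda)$ be the simplicial complex whose simplices are the sets of
  mutually orthogonal hyperbolic pairs.  If $\Lambda$ has $g$ planes, then
  $\mathcal K(\Lambda)$ is $\lfloor(g-4)/2\rfloor$-connected. \qed
\end{fact}

\begin{thm}[Centrality criterion]\label{thm:criterion}
  Assume that $\Lambda$ has six planes and that $W$ carries a frame.  Then $\Pi$ is
  the full stabiliser of $h$, and every $w\in W$ with $w\alpha=\pm\alpha$ commutes
  with $s$.
\end{thm}

\subsection{Proof of Theorem~\ref*{thm:criterion}}

\subsubsection*{Step 1: Two identities}

Let $(s_\beta,\beta)$ be any $\Pi$-conjugate of $(s,\alpha)$.  Then so is
$(s_\beta,-\beta)$.  Set $r:=s_\beta T(\beta)=T(-\beta)s_\beta$.  Since $s_\beta$
commutes with $\sigma$, Condition~(F2) gives
$T(-\beta)\sigma T(\beta)=r\sigma r=\sigma r\sigma$.  Conjugating by $\sigma$ yields
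the first identity below, and replacing $\beta$ by $-\beta$ yields the second:
\begin{equation}\label{eq:two}
  T'(\beta)\sigma T'(-\beta)=s_\beta T(\beta),\qquad
  T(\beta)\sigma T(-\beta)=s_\beta T'(\beta).
\end{equation}
If $\mu\in L$ satisfies $(\mu,\beta)=-1$, then $r_\beta\mu=\mu+\beta$, and hence
\begin{equation}\label{eq:back}
  T(-\mu)\,s_\beta T(\beta)\,T(\mu)=s_\beta=T'(-\mu)\,s_\beta T'(\beta)\,T'(\mu).
\end{equation}

\subsubsection*{Step 2: Exchanging two planes}

For a hyperbolic pair $k=(x,y)$ in $L$, set
$$
\omega(k):=T(y)T'(x)T(y).
$$
This element maps $h$ to $k$ and $k$ to $-h$, and fixes $L_k:=L\cap k^\perp$
pointwise.  We have $\omega(-k)=\omega(k)^{-1}$, and
$\pi\omega(k)\pi^{-1}=\omega(\pi k)$ for $\pi\in\Pi$.

\begin{claim}\label{claim:key}
  For every $\lambda\in L_k$, the elements $\omega(k)^{-1}T(\lambda)\omega(k)$ and
  $\omega(k)^{-1}T'(\lambda)\omega(k)$ lie in $\Pi$.
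\end{claim}
\begin{proof}
  The vectors $\lambda$ with this property form a subgroup of $L_k$.  It is
  invariant under the stabiliser of $k$ in $\Pi$, hence under $\EO(L_k)$ by (F1).
  By Fact~\ref{fact:SL2} and (F1), we may replace $(s,\alpha)$ by a $\Pi$-conjugate
  and assume that $\alpha\in L_k$.  By Lemma~\ref{lem:eichler}(2), it is then enough
  to treat $\lambda=\alpha$.  As $s$ commutes with $\omega(k)$, we may consider
  $sT(\alpha)$ and $sT'(\alpha)$ in place of $T(\alpha)$ and $T'(\alpha)$.

  The roots $\beta:=\alpha-x$ and $\gamma:=\alpha-y$ lie in the $\EO(L)$-orbit of
  $\alpha$.  Choose corresponding $\Pi$-conjugates $s_\beta$ and $s_\gamma$ of $s$.
  Now conjugate successively by $T(-y)$, $T'(-x)$ and $T(-y)$.  By \eqref{eq:two}
  and \eqref{eq:back}, the effect is
  \begin{align*}
    sT(\alpha)&\mapsto sT(\alpha)\mapsto s_\beta T(\beta)\mapsto s_\beta,\\
    sT'(\alpha)&\mapsto s_\gamma T'(\gamma)\mapsto s_\gamma\mapsto s_\gamma.\qedhere
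  \end{align*}
\end{proof}

\subsubsection*{Step 3: A local system on $\mathcal K(\Lambda)$}

Attach to each vertex $k$ of $\mathcal K(\Lambda)$ the set of cosets
$F(k):=\{w\Pi\mid wh=k\}$.  For an oriented edge $(k,k')$, define a transport map
$$
F(k)\to F(k'),\qquad w\Pi\mapsto w\,\omega(w^{-1}k')\,\Pi.
$$
These maps are well-defined and $W$-equivariant.  Transport from $h$ to $k$ and
back sends $\Pi$ to $\omega(k)\omega(-k)\Pi=\Pi$.  If $\{h,k,k'\}$ is a triangle,
then transport from $h$ through $k$ to $k'$ sends $\Pi$ to
$\omega(k)\omega(k')\Pi$.  By Claim~\ref{claim:key}, applied to $k'$ and to the
three factors of $\omega(k)$, this coset equals $\omega(k')\Pi$.  By equivariance,
$F$ is a local system of sets.

By Fact~\ref{fact:GRW}, there is a unique parallel section of $F$ with value $\Pi$
at $h$.  Its stabiliser in $W$ contains $\Pi$ and all $\omega(k)$.  By
Claim~\ref{claim:key}, it contains all $T(L_k)$ and $T'(L_k)$, and hence $T(L)$ and
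$T'(L)$.  By \eqref{eq:two} it contains $\sigma$, so it equals $W$ by (F3).
Consequently, $wh=h$ implies $w\Pi=\Pi$.  This is the first assertion.

\subsubsection*{Step 4: End of proof}

Assume that $w\alpha=\pm\alpha$.  Multiplying by $s$ if necessary, we may assume
that $w\alpha=\alpha$.  By Fact~\ref{fact:SL2}, the lattice $\alpha^\perp$ has two
planes.  Lemma~\ref{lem:eichler}(1) thus gives a product $w'$ of elements
$T(\lambda)$ and $T'(\lambda)$, with $\lambda\in L\cap\alpha^\perp$, such that
$w'h=wh$.  The element $w'$ fixes $\alpha$ and commutes with $s$.  By Step~3, the
element $w'^{-1}w$ lies in $\Pi$.  It fixes $\alpha$, and so commutes with $\sigma$,
$T(\alpha)$ and $T'(\alpha)$.  By \eqref{eq:two}, it commutes with $s$. \qed

\begin{cons}[Canonical reflections]\label{cons:canonical}
  In the setting of Theorem~\ref{thm:criterion}, let $\Phi:=W\alpha$.  The formula
  $s_{w\alpha}:=wsw^{-1}$ defines an involution $s_\beta=s_{-\beta}$ for each
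  $\beta\in\Phi$, and $ws_\beta w^{-1}=s_{w\beta}$.  In particular, involutions of
  adjacent roots braid.  If $\beta\in\Phi\cap L$, then $s_\beta\in\Pi$ and
  $(\beta,L)=\bZ$.  Conjugating $s_\beta$ by $T(\mu)$, where $(\mu,\beta)=-1$, shows
  that
  $$
  T(\beta)=s_\beta s_{\beta+e}.
  $$
  These roots $\beta$ span $L$ by Lemma~\ref{lem:eichler}(2).  Finally,
  $\sigma=s_{e+f}$ by \eqref{eq:two}.
\end{cons}

\subsection{Extending the homomorphism $T$}

\begin{lem}[Adding one reflection]\label{lem:extend}
  Let $T:M\to W$ be a homomorphism.  Let $t\in W$ be an involution acting as $r_v$,
  where $M\cap\bZ v=0$, and assume that $t$ commutes with $T(M\cap v^\perp)$.  Call
  an involution $s$ a \emph{partner} of $t$ if it respects $T$, braids with $t$, and
  acts as $r_x$ for a root $x\in M$ with $(x,v)=\pm1$ and $(x,M\cap v^\perp)=\bZ$.

  If $t$ has a partner, then $T$ has a unique extension to $M\oplus\bZ v$ that is
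  respected by $t$.  The extension is respected by every partner, and by every
  element that respects $T$ and commutes with $t$.
\end{lem}
\begin{proof}
  We have $M\oplus\bZ v=M+tM$.  This gives uniqueness and the last assertion.

  Let $s$ be a partner, and choose $a\in M\cap v^\perp$ with $(a,x)=1$.  Then
  $M=(M\cap v^\perp)\oplus\bZ\,sa$.  Set $z:=tsT(a)st=tT(sa)t$.  This element
  commutes with $T(M\cap v^\perp)$.  Since $t$ commutes with $T(a)$, we have
  $$
  szs=sts\,T(a)\,sts=tst\,T(a)\,tst=z.
  $$
  Hence $z$ commutes also with $sT(a)s=T(sa)$, and we can extend $T$ by setting
  $T(tsa):=z$.  By construction, $t$ respects the extension.  So does $s$, because it
  fixes both $tsa$ and $z$.
\end{proof}

\section{Products of chains}\label{sec:posets}

Here is the principal result of Part~\ref{part:1}.

\begin{thm}[Central kernel for products of chains]\label{thm:poset}
  Let $P=[D]^m$, where $m\geq3$, $D\geq7$ and $(m-1)(D-1)\geq17$.  Let $W$ be a
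  $P$-group.  Assume that the subgroup generated by the fourteen elements $s_p$ with
  $p\in[2]\times[7]\times[1]^{m-2}$ acts faithfully on $\Lambda_P$.  Then the kernel
  of $W\to\Or(\Lambda_P)$ is central.
\end{thm}

\subsection{Proof of Theorem~\ref*{thm:poset}}

\subsubsection*{Step 1: Setup}

For a subset $S\subseteq P$ that contains $o$, let $W_S$ be generated by the $s_p$
with $p\in S$.  We call $S$ \emph{framed} if $\Lambda_S$ has six planes and if the
action of $W_S$ on $\Lambda_S$ carries a frame whose involution $s$ is conjugate to
$s_o$.  By (R2), all $s_p$ are conjugate to $s_o$.  They therefore agree with the
canonical reflections of Consequence~\ref{cons:canonical}.  If $P$ is framed, then an
element acting trivially on $\Lambda_P$ commutes with every $s_p$.  It thus suffices
to show that $P$ is framed.

Choose a maximal chain $c_1<\dots<c_\ell$ in $[D]^{m-1}$ with $c_j=(j,1,\dots,1)$
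for $j\leq7$.  By assumption, $\ell\geq18$.  The elements $a_j=(1,c_j)$ and
$b_j=(2,c_j)$ form a ladder in $P$, with $a_1=o$.  Let $S_0$ consist of those with
$j\leq18$.  By Remark~\ref{rem:ladder}, the lattice $\Lambda_{S_0}$ has six planes.

\subsubsection*{Step 2: New generators for the ladder}

Let $v_1,\dots,v_{14}$ be the roots $a_1,b_1,\dots,a_7,b_7$.  For $8\leq j\leq18$,
set $v_{2j-1}:=a_j-a_{j-1}$ and $v_{2j}:=b_j-b_{j-1}$.  Write $t_k:=s_{v_k}$, in the
notation introduced after Definition~\ref{def:Pgroup}.  Let $W_k$ be generated by
$t_1,\dots,t_k$, and let $\Lambda_k$ be spanned by $v_1,\dots,v_k$.  Then
$W_{36}=W_{S_0}$, $\Lambda_{12}=\Lambda_Q$, and $W_{14}$ acts faithfully.

\begin{claim}\label{claim:ladder}
  For $k\geq15$, the element $t_k$ commutes with $W_{k-3}$ and with
  $t_{k-1}t_{k-2}t_{k-1}$.  The elements $t_{k-2}$, $t_{k-1}$, $t_k$ braid pairwise.
\end{claim}
\begin{proof}
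  By (R1) and (R3), the element $s_{a_j-a_{j-1}}$ commutes with $s_{a_i}$ for
  $i\neq j-1,j$ and with $s_{b_i}$ for $i\neq j-1$.  Likewise, $s_{b_j-b_{j-1}}$
  commutes with $s_{b_i}$ for $i\neq j-1,j$ and with $s_{a_i}$ for $i\neq j$.  This
  gives commutation with $W_{k-3}$.

  The involutions of a chain generate a quotient of a symmetric group.  Hence $t_k$
  braids with $t_{k-2}$, and $t_kt_{k-2}t_k$ is $s_{a_j-a_{j-2}}$ or
  $s_{b_j-b_{j-2}}$, for $k=2j-1$ or $k=2j$ respectively.  If $j=8$, read $s_{a_8}$
  or $s_{b_8}$ instead.  In each case this element commutes with $t_{k-1}$.

  The commutation relations just listed allow us to conjugate the pair
  $(s_{a_j-a_{j\pm1}},s_{b_j-b_{j-1}})$, first by $s_{a_{j\pm1}}$ and then by
  $s_{b_{j-1}}$, to $(s_{a_j},s_{b_j})$.  Similarly, $(t_{15},t_{14})$ is conjugate
  to $(s_{a_7},s_{b_7})$.  So consecutive $t_k$ braid, and the symmetry of (R3)
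  finishes the proof.
\end{proof}

The products of the corresponding roots are $0$ for the commuting pairs and $\pm1$
for the braiding pairs.

\subsubsection*{Step 3: The set $S_0$ is framed}

The vectors $b_1$ and $u_b$ of Remark~\ref{rem:ladder} span a hyperbolic plane in
$\Lambda_{12}$.  Its complement is isomorphic to $\II\oplus E_8$.  Let $h=(e,f)$
span the summand $\II$, and set $L_k:=\Lambda_k\cap h^\perp$ for $k\geq12$.  The roots
$v_{14},\dots,v_{36}$ are orthogonal to $h$.  By Fact~\ref{fact:SL2} and
Corollary~\ref{cor:big}, there is $g\in W_{12}$ with $gv_{13}\perp h$.  Set
$t'_{13}:=gt_{13}g^{-1}$.

Let $\sigma\in W_{12}$ be the element acting as $r_{e+f}$.  For $\lambda\in L_{14}$,
let $T(\lambda)\in W_{14}$ be the element acting as $E(e,\lambda)$.  These elements
exist by Fact~\ref{fact:Q} and Corollary~\ref{cor:big}, and are unique because
$W_{14}$ acts faithfully.  For the same reasons, $T$ is a homomorphism,
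$T(L_k)\subseteq W_k$ for $12\leq k\leq14$, and the stabiliser of $h$ in $W_{14}$
respects $T$ and commutes with $\sigma$.

We show by induction on $k=15,\dots,36$ that $T$ extends to a homomorphism
$L_k\to W_k$ that is respected by $t'_{13},t_{14},\dots,t_k$ and by the stabiliser
of $h$ in $W_{12}$.  Set
$$
\kappa:=r_{v_{k-1}}(v_{k-2})\quad\text{and}\quad t_\kappa:=t_{k-1}t_{k-2}t_{k-1},
\quad\text{so that}\quad\Lambda_{k-1}\cap v_k^\perp=\Lambda_{k-3}\oplus\bZ\kappa.
$$
We first check that $t_k$ commutes with $T(L_{k-1}\cap v_k^\perp)$.
\begin{itemize}
\item If $k=15$, then $\kappa=a_7-b_7$ is adjacent to $b_1$.  By
  Corollary~\ref{cor:big} and faithfulness, $T(L_{14}\cap v_{15}^\perp)$ lies in the
  group generated by $W_{12}$ and $t_\kappa$.  This group commutes with $t_{15}$.
\item If $k\geq16$, then $\kappa\in L_{k-1}$ and $t_\kappa$ respects $T$.  The root
  $\kappa$ is adjacent to $b_1$ if $k=16$, and to $v_{k-4}$ if $k\geq17$.  Projecting
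  to $h^\perp$, we find $\lambda\in L_{k-3}$ with $(\lambda,\kappa)=1$.  Now $t_k$
  commutes with $T(L_{k-3})$ and with
  $t_\kappa T(\lambda)t_\kappa=T(\lambda-\kappa)$.
\end{itemize}
In the language of Lemma~\ref{lem:extend}, the element $t_{k-1}$ is a partner of
$t_k$, and so is $t_{k-2}$ if $k\geq16$.  Indeed, their roots have product $\pm1$
with the projection of $\kappa$ to $h^\perp$.  Using $g\kappa$ instead, we see that
$t'_{13}$ is a partner of $t_{15}$.  All other elements under consideration commute
with $t_k$.  Lemma~\ref{lem:extend} completes the induction.  By \eqref{eq:eichler},
each $T(\lambda)$ still acts as $E(e,\lambda)$.

It remains to check Definition~\ref{def:frame}, with $s=s_{b_1}$.  The group $\Pi$
contains $t'_{13},t_{14},\dots,t_{36}$ and the stabiliser of $h$ in $W_{12}$.  Its
image therefore contains the reflections in the roots
$$
b_1,\quad\gamma,\quad\gamma+u_b,\quad gv_{13},\quad v_{14},\dots,v_{36},\quad
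a_j-a_7,\quad b_j-b_7,
$$
where $\gamma$ runs through the roots of $E_8$ and $8\leq j\leq13$.  This set is
connected and spans $L_{36}$, and its last twelve members form a $Q$-system.
Corollary~\ref{cor:big} gives (F1).  Condition~(F2) holds because $W_{12}$ acts
faithfully.  By Fact~\ref{fact:SL2}, each generator of $W_{12}$ can be conjugated into
the stabiliser of $h$ using $T(L_{12})$ and $T'(L_{12})$.  This gives (F3).

\subsubsection*{Step 4: Adding one element}

Let $S\supseteq S_0$ be framed, and let $p\in P\setminus S$.  The roots
$$
q^\flat:=q-(q,p)\,o,\qquad q\in S\setminus\{o\},
$$
form a basis $R(S,p)$ of $M:=\Lambda_S\cap p^\perp$.  By (R1) and (R3), their
canonical reflections commute with $s_p$.

\begin{claim}\label{claim:add}
  If $R(S,p)$ is connected and contains a $Q$-system, then $S\cup\{p\}$ is framed.
\end{claim}
\begin{proof}
  Let $Z$ be the centraliser of $s_p$ in $W_S$.  By Corollary~\ref{cor:big}, its image
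  contains $\EO(M)$.  By Fact~\ref{fact:SL2}, each summand $\II\oplus\II$ of
  $\Lambda_S$ contains a hyperbolic pair orthogonal to $p$.  Hence $M$ has three
  planes.

  Let $M_Q\subseteq M$ be the span of the $Q$-system.  By Fact~\ref{fact:Q}, every root
  of $M_Q$ has a canonical reflection, and this reflection lies in $Z$.  By
  Lemma~\ref{lem:eichler}(1), we may conjugate the frame of $S$ so that $h$ lies in
  $M_Q$.  Then $\sigma\in Z$.  Write $L=\Lambda_S\cap h^\perp$, and let $Z_h$ be the
  stabiliser of $h$ in $Z$.  By Theorem~\ref{thm:criterion}, we have $Z_h\subseteq\Pi$.
  The image of $Z_h$ contains $\EO(M\cap L)$.

  Pick a root $\beta\in M_Q\cap L$.  Then $T(\beta)=s_\beta s_{\beta+e}$ lies in $Z$.
  Conjugating by $Z_h$ and applying Lemma~\ref{lem:eichler}(2), we obtain
  $T(M\cap L)\subseteq Z$.  Next, use Fact~\ref{fact:SL2} to choose $z\in Z$ with
  $x:=zo\perp h$.  The element $s_x=zs_oz^{-1}$ lies in $\Pi$ and braids with $s_p$.
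  Since $(o,q^\flat)=\pm1$, we have $(x,M\cap L)=\bZ$.  So $s_x$ is a partner of
  $s_p$.

  Lemma~\ref{lem:extend} now extends $T$ to $L\oplus\bZ p$, and the new group $\Pi$
  contains $Z_h$, $s_x$ and $s_p$.  By Consequence~\ref{cons:canonical} and
  \eqref{eq:eichler}, each $T(\lambda)$ acts as $E(e,\lambda)$ on the larger lattice.
  Condition~(F1) follows from Lemma~\ref{lem:eichler}(3), applied to $M\cap L$ with
  first $x$ and then $p$.  Condition~(F2) holds for $s=s_\beta$, by
  Consequence~\ref{cons:canonical}.  Finally, by Fact~\ref{fact:SL2}, each
  $s_{q^\flat}$ can be conjugated into $Z_h$ using $T(M\cap L)$ and $T'(M\cap L)$, and
  $z$ can be chosen in the group generated by these.  As $s_o$ and the $s_{q^\flat}$
  generate $W_S$, Condition~(F3) follows.
\end{proof}

\subsubsection*{Step 5: Finding $Q$-systems}

We claim that $R(S,p)$ always contains a $Q$-system.  Write $p=(i,y)$ with
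$y\in[D]^{m-1}$.  Divide the seventeen indices $2\leq j\leq18$ into three intervals,
according to whether $c_j\leq y$, $c_j$ is incomparable with $y$, or $c_j>y$.  The
numbers $(a_j,p)$ and $(b_j,p)$ are constant on each interval.  They differ from each
other on at most one interval: the first if $i=1$, the last if $i=2$, and none if
$i\geq3$.

So either they agree on an interval of length six, or they differ on one of length
seven.  In the first case, the $a_j^\flat$ and $b_j^\flat$ form a $Q$-system.  In the
second, $(a_k^\flat,b_j^\flat)$ equals $-1$ for $j<k$ and $0$ otherwise, so the
$-b_j^\flat$ and $a_{j+1}^\flat$ form a $Q$-system.

\subsubsection*{Step 6: End of proof}

We list the elements of $P\setminus S_0$ in such an order that $R(S,p)$ is connected
at each stage.  Call $q\in S\setminus\{o\}$ \emph{near} if it is comparable with $p$,
and \emph{far} otherwise.  The roots of two elements of the same kind are adjacent
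exactly if the elements are comparable.  The roots of a near and a far element are
adjacent exactly if the elements are incomparable.

First add $a_{19},b_{19},\dots,a_\ell,b_\ell$, and then the greatest element
$\hat1$ of $P$.  If $p$ is one of the $b_j$ or $\hat1$, all elements are near, and
$a_2<b_2$ joins the two rows of the ladder.  If $p$ is one of the $a_j$, the first row
is near, the second is far, and $a_2$ is incomparable with $b_1$.  From now on, all
near elements are joined through $\hat1$.  So we only need to join each far element to
a near one.

The $\nu$-th \emph{axis} of $P$ consists of the elements whose coordinates other than
the $\nu$-th equal $1$.  Next add the missing elements of the axes, in any order.
\begin{itemize}
\item Let $p$ lie on the first axis.  Then $a_\ell$ and $b_\ell$ are far, every far
  element is $\leq b_\ell$, and $a_\ell$ is incomparable with the near element $b_1$.
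\item Let $p$ lie on another axis.  Then $b_1$ is far, and incomparable with the near
  element $a_\ell$.  Every far $b_j$ and every element of the first axis is comparable
  with $b_1$.  If $a_j$ is far, then so is $b_j$.  There remains a far element $q$ on a
  third axis.  Let $j$ be least such that $a_j\geq p$ or $a_j\geq q$.  Only one of the
  two holds, because the chain is maximal.  So $a_j$ is either near and incomparable
  with $q$, or far and $\geq q$.
\end{itemize}

Finally, add the remaining elements in any order.  If $q$ is far, choose $\nu$ with
$q_\nu<p_\nu$.  The element of the $\nu$-th axis with coordinate $p_\nu$ is near and
incomparable with $q$.

By Step~3, Claim~\ref{claim:add} and Step~5, the poset $P$ is framed. \qed

\part{Hypersurfaces}\label{part:2}

From now on, $n$ and $d$ are as in Theorem~\ref{thm:main}.  We set $m:=n+1$,
$D:=d-1$ and $P:=[D]^m$, so that the numerical assumptions of
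Theorem~\ref{thm:poset} hold.  Intersection forms are multiplied by $(-1)^{n/2}$, which
turns vanishing cycles into roots.

\section{Generators for the discriminant complement}\label{sec:generators}

\subsection{The hyperplane at infinity}\label{ssec:infinity}

Let $U'\subset U$ consist of the hypersurfaces $X$ whose section $X_\infty$ by a fixed
hyperplane is smooth.  We describe them by polynomials $F(x_1,\dots,x_m)$.  The group
$\pi_1(U')$ acts on $\Lambda:=H_n(X\setminus X_\infty,\bZ)$, and the Gysin sequence
gives an equivariant exact sequence
$$
0\to R\to\Lambda\to H\to0,\qquad R=H_{n-1}(X_\infty,\bZ).
$$
Here $R$ is the radical of $\Lambda$, and $H$ is non-degenerate.

\begin{lem}\label{lem:pencil}
  Assume that $F\in U'$ has $D^m$ distinct critical values.  Consider the meridians in
  the pencil $(F-t)_{t\in\bC}$ along a distinguished system of paths.  Their vanishing
  cycles form a basis of $\Lambda$.  They generate a normal subgroup of $\pi_1(U')$,
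  which maps onto $\pi_1(U)$.
\end{lem}
\begin{proof}
  After rescaling, $F$ is a Morsification of its leading form, whose Milnor fibre is
  $X\setminus X_\infty$.  The first assertion is thus Brieskorn's theorem on
  distinguished bases, \cite[Sect.~1]{Ebe19}.  Forgetting the constant term makes a
  dense Zariski-open subset of $U'$ into a fibre bundle, with our punctured pencil as a
  fibre.  Since the fundamental group of that subset maps onto $\pi_1(U')$, normality
  follows.  The image in $\pi_1(U)$ is normal and contains a meridian.  As the
  discriminant is irreducible, it is the whole group.
\end{proof}

Let $A$ be the affine space of polynomials with leading form $x_1^d+\dots+x_m^d$.  Those
whose critical values all lie in the open lower half-plane form an open subset of $A$,
contained in $U'$.  It is contractible, by means of the homotopy
$s^dF(x/s)-\sqrt{-1}\,(1-s)$.  We use this set as base point.

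\subsection{Sums of polynomials in one variable}

Call a monic polynomial $f(x)$ of degree $d$ \emph{admissible} if its critical values
lie in the closed lower half-plane.  Over the open upper half-plane, $f$ is then a
trivial covering.  We label its sheets $0,\dots,D$ according to their behaviour at
infinity.  A simple critical point with real value joins two sheets, and the
corresponding transposition is its \emph{type}.

If $f$ has $D$ distinct real critical values, then the product of their types, taken
from left to right, is a fixed $d$-cycle.  We choose the labels so that this cycle is
$(0\,1)(0\,2)\cdots(0\,D)$, and call any sequence of $D$ transpositions with this product
a \emph{factorisation}.  By Riemann's existence theorem, every factorisation occurs with
every increasing sequence of real critical values, and the critical values can be moved
freely.  Write $\tau\prec\tau'$ if $\tau$ precedes $\tau'$ in some factorisation.  For
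$0<k<l<j$, Hurwitz moves show that
\begin{equation}\label{eq:order}
  (0\,k)\prec(0\,l),\qquad(0\,l)\prec(k\,l),\qquad(0\,j)\prec(k\,l).
\end{equation}

Let $\cW(\tau)$ be the set of admissible polynomials that have exactly one critical point
with real value, this point being simple of type $\tau$.  The set $\cW(\tau)$ is
connected.  Indeed, up to translation of $x$, its members with distinct critical values
form a covering of a connected configuration space.  The fibre is the set of
factorisations that begin with $\tau$, and Hurwitz moves on the other $D-1$ entries act
transitively on it, \cite[Prop.~1.6.1]{Bes}.

\begin{construction}[Meridians indexed by transpositions]
  Let $\tau=(\tau_1,\dots,\tau_m)$ be a tuple of transpositions.  Choose
  $f_\nu\in\cW(\tau_\nu)$ and set $F=\sum f_\nu(x_\nu)$.  Then $F$ has exactly one
  critical point with real value $c$, and this point is non-degenerate.  Let
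  $u(\tau)\in\pi_1(U')$ be the loop $F-t$, where $t$ runs around a small circle about
  $c$, starting in the upper half-plane.  By connectedness, $u(\tau)$ does not depend on
  the choices.  For $p\in P$, set $u_p:=u\bigl((0\,p_1),\dots,(0\,p_m)\bigr)$.
\end{construction}

The same loop arises if the $f_\nu$ have further real critical values, as long as no
other critical point of $F$ has the value $c$.  To see this, push the further values
slightly downwards.  In particular, we may give each $f_\nu$ the factorisation
$(0\,1),\dots,(0\,D)$ and general real critical values.  Then the $u_p$ are the meridians
along a distinguished system of paths, and Lemma~\ref{lem:pencil} applies to them.

\begin{prop}[Relations]\label{prop:relations}
  Modulo squares of meridians of the discriminant, the $u_p$ satisfy Relations
  \textup{(R1)--(R3)}.  Their vanishing cycles, suitably oriented, identify $\Lambda$
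  with $\Lambda_P$.
\end{prop}
\begin{proof}
  We use three kinds of degeneration.

  (a) Assume that in each place the entries of $\tau$ and $\tau'$ occur in a common
  factorisation, and that $\tau_\nu\prec\tau'_\nu$ and $\tau'_\mu\prec\tau_\mu$ for some
  $\nu\neq\mu$.  Then the real critical values of the $f_\nu$ can be chosen so that the
  sums belonging to $\tau$ and $\tau'$ have the same value $c$, while no third sum has
  this value.  The hypersurface $F=c$ has exactly two nodes.  The discriminant has two
  transversal branches there, so $u(\tau)$ and $u(\tau')$ commute.

  (b) Assume that $\tau$ and $\tau'$ differ in one place only, where their entries are
  disjoint and occur in a common factorisation.  Make the two entries consecutive and let
  their critical values coincide.  Again we obtain two nodes, and the loops commute.

  (c) Consider three tuples that differ only in place $\nu$, where they have the entries
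  $(0\,k)$, $(0\,l)$ and $(k\,l)$.  Let the only real critical value of $f_\nu$ come from
  a point that joins the sheets $0$, $k$ and $l$.  We obtain a hypersurface with a single
  cusp.  The three loops lie in the local fundamental group of the discriminant
  complement.  Modulo squares of meridians, this is the symmetric group of the three
  sheets, and the loops are its three transpositions.

  Relation~(R1) follows from (a).  For the others, let $p<q$, and let $r>q$ when
  discussing (R3).  Choose $\nu$ with $k:=p_\nu<l:=q_\nu$.  Let $g$ be the loop whose
  tuple agrees with that of $p$, except for the entry $(k\,l)$ in place $\nu$.  By (c), it
  conjugates $u_p$ to $u_{p'}$, where $p'$ arises from $p$ by raising the $\nu$-th
  coordinate to $l$.  If $p'\neq q$, then $g$ commutes with $u_q$ and $u_r$, by (a) and
  \eqref{eq:order}.  We may then replace $p$ by $p'$.  Repeating this, we may assume that
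  $p'=q$.  Now (c) gives (R2) and shows that $g=u_pu_qu_p$.  This element commutes with
  $u_r$: by (b) if $r$ differs from $q$ only in place $\nu$, and by (a) otherwise.  This
  is (R3).

  The vanishing cycles $\delta_p$ are linearly independent.  Reflections in independent
  roots commute or braid only if the product of the roots is $0$ or $\pm1$, respectively.
  Orient the cycles so that $(\delta_o,\delta_p)=1$ for $p\neq o$.  For $o<p<q$,
  Relation~(R3) then forces $(\delta_p-\delta_o,\delta_q)=0$, that is,
  $(\delta_p,\delta_q)=1$.
\end{proof}

\subsection{The singular point of type $E_{14}$}

\begin{construction}[The hypersurface $X_0$]
  Choose admissible polynomials $f_\nu$, each with exactly one critical point of real
  value.  Let this point join the sheets $0,1,2$ for $\nu=1$, the sheets $0,\dots,7$ for
  $\nu=2$, and the sheets $0,1$ for $\nu\geq3$.  Let $c$ be the real critical value of
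  $F=\sum f_\nu(x_\nu)$, and let $X_0$ be the projective closure of $\{F=c\}$.  It has
  exactly one singular point, of type $E_{14}$.
\end{construction}

Polynomials of degree at most $7\leq d-1$ span the Jacobian algebra of this point, so $A$
induces a versal deformation.  Let $\pi_{\rm loc}\subseteq\pi_1(U')$ be the image of the
local fundamental group of the discriminant complement at $X_0$.  If
$p\in[2]\times[7]\times[1]^{m-2}$, then each $f_\nu$ lies in the closure of
$\cW\bigl((0\,p_\nu)\bigr)$.  Consequently,
\begin{equation}\label{eq:local}
  u_p\in\pi_{\rm loc}\qquad\text{for all }p\in[2]\times[7]\times[1]^{m-2}.
\end{equation}

To describe the kernel of the local monodromy, let $B\cong\bC^{13}$ parametrise the
affine surfaces
$$
z^2=x^3+a(y)x+y^8+b(y),\qquad\deg a\leq5,\quad\deg b\leq6,
$$
and let $B^\circ\subset B$ be the locus of smooth ones.  The weights $(8,3,12)$ for
$(x,y,z)$ define an action of $\bC^*$ on $B$ with positive weights.  The form
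$dx\wedge dy/z$ has weight $-1$.  The Milnor lattice $V$ is non-degenerate of signature
$(12,2)$, and the periods of this form lie in a connected component $\Omega$ of
$\{\omega\in V_\bC\mid(\omega,\omega)=0,\ (\omega,\bar\omega)<0\}$.

\begin{fact}[Brieskorn and Looijenga, \cite{Bri,Loo84}, see also \cite{Loo03}]\label{fact:BL}
  Let $\widetilde B\to B^\circ$ be the covering defined by the kernel of the monodromy on
  $V$.  The period map identifies $\widetilde B$ with the complement in $\Omega$ of a
  locally finite union of hyperplane sections.  The coordinates of $B$ become meromorphic
  functions on $\Omega$. \qed
\end{fact}

\begin{prop}[The local kernel]\label{prop:local}
  The group $\pi_{\rm loc}\cap\ker\bigl(\pi_1(U')\to\Or(\Lambda)\bigr)$ is generated by
  degeneration loops with central fibre $X_0$.
\end{prop}
\begin{proof}
  Adding squares of new variables changes neither the versal base nor its discriminant,
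  and adding an even number of them does not change the monodromy.  So the germ $(B,0)$
  embeds into $(A,F-c)$.  The space $B$ contains Morsifications together with their
  pencils of level sets.  Hence $\pi_1(B^\circ)$ maps onto $\pi_{\rm loc}$.  Since $V$ is
  non-degenerate, it embeds into $\Lambda$, and an element of $\pi_{\rm loc}$ acts
  trivially on $\Lambda$ exactly if it does so on $V$.  The group in question is thus the
  image of $\pi_1(\widetilde B)$.

  The space $\Omega$ is a $\bC^*$-bundle over a contractible domain.  By
  Fact~\ref{fact:BL}, the group $\pi_1(\widetilde B)$ is therefore generated by an orbit
  $\zeta$ of the circle action and by meridians of the hyperplane sections.  The loop
  $\zeta$ belongs to the disc $t\mapsto t\cdot b$, which is centred at $0\in B$.  A
  meridian $\gamma$ belongs to a map $\varphi:\bD\setminus\{0\}\to B^\circ$ that is
  meromorphic at $0$.  For $k\gg0$, the map $t\mapsto t^k\cdot\varphi(t)$ extends
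  holomorphically with value $0$, and its loop is $\gamma\zeta^k$.
\end{proof}

\section{Proof of Theorem~\ref*{thm:main}, generators for the kernel}\label{sec:proof}

\subsection*{Step 1: Reduction to Theorem~\ref*{thm:poset}}

Let $N'\subseteq\pi_1(U')$ be the normal closure of the group in
Proposition~\ref{prop:local}.  It contains the square of one meridian of the discriminant,
and hence of all.  Set $G':=\pi_1(U')/N'$ and $G:=\pi_1(U)/N$.  By
Proposition~\ref{prop:local}, there is a surjection $G'\to G$.  Call its kernel $J$.

Let $s_p\in G'$ be the class of $u_p$, and let $W\subseteq G'$ be generated by these
classes.  By Lemma~\ref{lem:pencil}, the group $W$ is normal in $G'$, and $G'=WJ$.  By
Proposition~\ref{prop:relations}, it is a $P$-group.  By \eqref{eq:local} and the
definition of $N'$, it satisfies the assumption of Theorem~\ref{thm:poset}.  So the kernel
of $W\to\Or(\Lambda)$ is central in $W$.

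\subsection*{Step 2: The radical}

Embed $H\otimes\Lambda$ into $\operatorname{End}(\Lambda)$ by sending $\lambda\otimes\mu$ to
the map $x\mapsto(x,\lambda)\mu$.  Every product of reflections lies in
$\mathrm{id}+H\otimes\Lambda$.  An element of $W$ that acts trivially on $H$ therefore acts
on $\Lambda$ through the abelian group $\mathrm{id}+H\otimes R$.

\begin{claim}\label{claim:radical}
  The group $W\cap J$ maps onto $\mathrm{id}+H\otimes R$.
\end{claim}
\begin{proof}
  Write the image as $\mathrm{id}+I$.  Let $\tau\in J$ and $p\in P$.  As $\tau$ acts
  trivially on $H$, the vector $r:=\tau\delta_p-\delta_p$ lies in $R$.  The commutator
  $s_p\tau s_p\tau^{-1}$ lies in $W\cap J$ and acts as $\mathrm{id}-\delta_p\otimes r$.  The
  group $I$ is invariant under $W$, which fixes $R$ pointwise, and the $W$-orbit of
  $\delta_p$ spans $\Lambda$.  Thus $H\otimes r\subseteq I$.  Varying $p$, we find that
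  $$
  H\otimes(\tau-1)R\subseteq H\otimes(\tau-1)\Lambda\subseteq I.
  $$

  It remains to show that the groups $(\tau-1)R$ span $R$.  Since $G'=WJ$, the image of
  $J$ in $\GL(R)$ equals that of $\pi_1(U')$.  This is the full monodromy group of the
  odd-dimensional hypersurface $X_\infty$, because $U'$ is Zariski-open in an affine bundle
  over the space of such hypersurfaces.  By Lefschetz theory, the vanishing cycles of
  $X_\infty$ span $R$ and are conjugate up to sign.  In particular, they are primitive.  The
  skew intersection form of $X_\infty$ is unimodular.  The Picard--Lefschetz formula
  therefore shows that each vanishing cycle lies in some $(\tau-1)R$.
\end{proof}

An element of $K/N$ lifts to $W$.  By Claim~\ref{claim:radical}, the lift can be chosen to
act trivially on $\Lambda$.  It is then central in $W$, by Step~1.  As $W$ maps onto $G$,
the group $K/N$ is central in $G$.

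\subsection*{Step 3: End of proof}

The central extension gives an exact sequence
$$
H_2(\Gamma,\bZ)\to K/N\to H_1(G,\bZ).
$$
The last group has order at most two, because $G$ is generated by conjugate involutions.
The group $\Gamma$ is arithmetic by \cite{Bea}, so $H_2(\Gamma,\bZ)$ is finitely generated
by \cite{BS}.

In our range of $n$ and $d$, the primitive Hodge numbers $h^{n/2,n/2}$ and
$h^{n/2+1,n/2-1}$ both exceed $100$, as one reads off from the Jacobian ring of the Fermat
polynomial.  By the Hodge--Riemann relations, so do both indices of inertia of $H$.  Degree
two is then well within the range of Borel's theorem \cite{Bor}, which says that the real
cohomology of an arithmetic group in low degree is represented by invariant forms on the
symmetric space.  That space is irreducible and not Hermitian, so it carries no non-zero
invariant two-form.  Hence $H^2(\Gamma,\bR)=0$.  It follows that $H_2(\Gamma,\bZ)$ and $K/N$
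are finite. \qed

\section{Proofs of the applications}\label{sec:applications}

\subsection{Proof of Theorem~\ref*{thm:completion}}

The map $\pi_1(U_0)\to\pi_1(Y)$ is surjective, the local system extends to $Y$, and the
kernel of $\pi_1(U_0)\to\Gamma_0$ is $K$.  By Theorem~\ref{thm:main}, it suffices to show
that every degeneration loop in $K$ becomes trivial in $\pi_1(Y)$.

The punctured disc that defines such a loop lifts to $U_0$, and the lift extends to a disc
in the chosen compactification.  Assume that its centre lies on the boundary components
$D_1,\dots,D_k$, with intersection multiplicities $a_i>0$.  Since $\Gamma_0$ is neat, the
local monodromies are unipotent.  Their logarithms $N_i$ commute and satisfy
$\sum a_iN_i=0$.  By \cite{CK}, all positive linear combinations of the $N_i$ define the
same weight filtration.  So they all vanish, and hence every $N_i$ vanishes.  The disc
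therefore lies in $Y$. \qed

\subsection{Proof of Theorem~\ref*{thm:rigid}}

By Selberg's lemma, there is a subgroup $\pi'\subseteq\pi_1(U)$ of finite index such that
$r(\pi')$ is torsion-free.  The group $r(K)$ is finite by Theorem~\ref{thm:main}, so
$r|_{\pi'}$ factors through $\rho(\pi')$.  After shrinking $\pi'$, the group $\rho(\pi')$
lifts isomorphically to an arithmetic subgroup of $\Spin(H)$.  The latter group is simply
connected, absolutely almost simple over $\mathbb Q$, and of real rank at least two.  By
Margulis' superrigidity theorem \cite[Ch.~VIII]{Mar}, every complex representation of such
an arithmetic group agrees with an algebraic representation on a subgroup of finite index.
\qed

\end{document}
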